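\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{proposition}[dummy]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{convention}[dummy]{Convention}
\newtheorem{remark}[dummy]{Remark}
\newtheorem{construction}[dummy]{Construction}
\newtheorem{observation}[dummy]{Observation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bc}{\mathbf{c}}

\begin{document}

\title[Generating families and Hilbert's tenth problem]{Generating families for Legendrian surfaces and Hilbert's tenth problem}
\author{Claude}
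\date{Autonomous unpublished manuscript}

\begin{abstract}
To each integer polynomial $P$ we associate a Legendrian $2$-sphere in standard contact $\R^5$ that has a generating family if and only if $P$ has an integer zero. The sphere has an augmentation over every field in which $P$ has a zero. Hence a Legendrian surface with an augmentation need not have a generating family, which answers a question of Rutherford and Sullivan. Moreover, no algorithm decides which Legendrian $2$-spheres have generating families.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

A Legendrian link in $J^1\R$ has a linear at infinity generating family exactly when its Legendrian contact homology differential graded algebra (DGA) has a $\Z$-graded augmentation to $\Z/2$. Both conditions are equivalent to the existence of a graded normal ruling, which can be checked by inspecting the front \cite{ChP, Fuchs, FI, FR, Sabloff}. For Legendrian surfaces, Rutherford and Sullivan computed the DGA by cellular formulas \cite{RuSu1, RuSu2}, so the existence of an augmentation to $\Z/2$ is again a finite problem. They went on to prove that a tame at infinity generating family always produces such an augmentation, and they asked whether the converse holds \cite[Theorem 1.1 and Section 1.1(i)]{RuSu3}.

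We show that the converse fails, and that no computable condition can take the place of augmentations. In the statement, an \emph{$R$-sheaf} on a Legendrian is a sheaf of $R$-modules of microlocal rank one. Definitions appear in Section \ref{sec:Background}.

\begin{theorem} \label{thm:Main}
There is an algorithm that assigns to each $P \in \Z[u_1, \ldots, u_m]$ a Legendrian $2$-sphere $\Lambda_P \subset J^1\R^2 = \R^5$ with the following properties.
\begin{enumerate}
\item The following are equivalent:
\begin{enumerate}
\item $P$ has a zero in $\Z^m$.
\item $\Lambda_P$ has a linear at infinity generating family.
\item $\Lambda_P$ has a tame at infinity generating family.
\item $\Lambda_P$ has a $\Z$-sheaf.
\end{enumerate}
\item If $P$ has a zero over a commutative ring $R$, then $\Lambda_P$ has an $R$-sheaf. If in addition $R$ is a field, then the DGA of $\Lambda_P$ has a $\Z$-graded augmentation to $R$.
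\end{enumerate}
\end{theorem}

The polynomial $(2u+1)(3u+1)$ has a zero in every field and none in $\Z$. This gives:

\begin{corollary} \label{cor:Question}
There is a Legendrian $2$-sphere in $\R^5$ that has a $\Z$-graded augmentation to every field, and in particular to $\Z/2$, but has no tame at infinity generating family.
\end{corollary}

By the Davis--Putnam--Robinson--Matiyasevich theorem, no algorithm decides whether an integer polynomial has an integer zero \cite{Mat}. Multiplying by $(2u+1)(3u+1)$ does not change the answer, so we also obtain:

\begin{corollary} \label{cor:Undecidable}
No algorithm decides whether a Legendrian $2$-sphere in $\R^5$ has a linear at infinity (or tame at infinity) generating family. This remains true for spheres that have $\Z$-graded augmentations to all fields.
\end{corollary}

The same statements hold for $n$-spheres in $\R^{2n+1}$ for all $n \geq 2$; see Remark \ref{rem:Higher}. We do not determine whether (d) implies (b) for every Legendrian surface.

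\subsubsection{Earlier work}
If no condition is imposed at infinity, then generating families exist exactly when the stable Gauss map is null-homotopic \cite{Giroux, Latour}. Li proved that an exact filling with trivial stable Gauss map gives a linear at infinity family \cite{Li}. Courte and Shende recently reduced the classification of generating families to that of sheaves of spectra together with tangential data \cite{CS}. They do not address when such sheaves exist, and our proof does not use their theorem. Over bases that are not simply connected, \cite{RuSu3} uses monodromy to rule out particular kinds of tame families. Undecidability theorems for Stein manifolds \cite{Seidel, McLean} and for abstract DGAs \cite{MR} concern isomorphism problems.

Three of our ingredients have precedents. Addition is encoded by the trivalent vertex of Treumann and Zaslow \cite{TZ}. The annulus of Section \ref{ssec:Annulus} is a variant of the twist spun torus knots of Ekholm and K\'alm\'an \cite{EK}. The dependence of sheaf moduli on the ground field was exploited for twist spuns in \cite{HR} and for weaves in \cite{CZ}. Finally, Lemma \ref{lem:Double} adapts the doubling construction of \cite{ACGK}.

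\subsubsection{Outline of proof}
Two consecutive critical points of adjacent indices have an incidence number, defined up to sign. These numbers will be our unknowns. In Section \ref{sec:Arithmetic}, we rewrite $P=0$ as a system of sums and products in which all signs are ambiguous. Such a system cannot by itself tell $\Z$ from $\Z/2$, since a solution modulo $2$ lifts to one with values in $\{0,1\}$. However, a single unknown that is forced to be even and non-zero is enough to recover all of arithmetic.

In Sections \ref{sec:Tangles}--\ref{sec:Assembly}, we build a Legendrian surface with boundary, $L$, whose incidence numbers must solve the system. The even unknown comes from a front over an annulus. Its monodromy $M \in GL_3(\Z)$ is forced to have order $7$ modulo $2$, although no element of $GL_3(\Z)$ has order $7$. In Section \ref{sec:GF}, we use solutions of the system to construct sheaves and generating families for $L$. In Section \ref{sec:Sphere}, we close up $L$ to a sphere.

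\subsubsection{Strategies for reading}
The central computation is Lemma \ref{lem:Annulus}, which can be read directly after Section \ref{ssec:Unit}. The obstruction to generating families uses only the integral homology of sublevel sets. Spectra enter only as bookkeeping for the handle moves in Section \ref{sec:GF}.

\section{Background} \label{sec:Background}

\subsection{Generating families}

Let $U \rightarrow B$ be a submersion and $f : U \rightarrow \R$ a smooth function whose fiber derivative vanishes transversally. We say $f$ {\bf generates} $L \subset J^1B$ if $(x, \partial_x f, f)$ maps the fiber critical set diffeomorphically onto $L$. The family is {\bf linear at infinity} if $U = B \times \R^k$ and $f$ agrees with a fixed non-zero linear form outside of a compact set. As in \cite{RuSu3}, it is {\bf tame at infinity} if $U = U' \times \R^k$, where $U'$ is a bundle of closed manifolds, and $f$ agrees outside of a compact set with a fixed non-zero linear form or non-degenerate quadratic form on $\R^k$.

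A {\bf stabilization} adds a non-degenerate quadratic form in new variables. Stabilizations of linear at infinity families are again linear at infinity after a fiberwise diffeomorphism. The existence of such a family is invariant under Legendrian isotopy. See \cite{Chekanov, ST}.

A {\bf tangle} is a front over an interval with finitely many crossings and cusps. It is equipped with a Maslov potential, whose values we call {\bf degrees}. Strands and sheets are always listed from bottom to top. We specify fronts only up to fiber preserving isotopy of $B \times \R$. In particular, we make them horizontal near any chosen point over which the sheets are smooth and distinct.

\subsection{Filtered objects}

Let $R$ be a commutative ring or the sphere spectrum $\bS$. We work in the stable $\infty$-category of $R$-modules, i.e.\ with chain complexes or with spectra, and we write $Y/X$ for the cone of a map $X \rightarrow Y$.

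A {\bf filtered object} is a sequence $X = (0 = X_0 \rightarrow X_1 \rightarrow \cdots \rightarrow X_m)$ with $X_i/X_{i-1} \simeq R[d_i]$. We call these quotients the {\bf cells} of $X$, and $d_i$ their degrees. The {\bf subquotient} of the cells $i+1, \ldots, j$ is $X_j/X_i$. We say $X$ is {\bf acyclic} if $X_m \simeq 0$. In this case, $X * Y$ denotes the sequence $X$ followed by the sequence $Y$.

A {\bf pair} consists of two consecutive cells with degrees $d, d+1$. Its {\bf value} is the attaching map between the two cells. This is an element of $\pi_0R$, defined up to a unit. For $R = \Z$ or $\bS$ we may take it to be a non-negative integer. It is then determined by the homology of the subquotient.

There are three moves on filtered objects:
\begin{itemize}
\item A {\bf crossing} replaces $X_i$ by $X_i'$, where $X_{i-1}, X_i, X_i', X_{i+1}$ form a pushout square. Choosing $X_i'$ amounts to choosing a lift to $X_{i-1}$ of the attaching map of the cell $i+1$. In particular, the cells of a pair can cross exactly when its value is $0$.
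\item If $X_{i-1} \rightarrow X_{i+1}$ is an equivalence, then a {\bf death} deletes the cells $i$ and $i+1$.
\item A {\bf birth} is the inverse of a death.
\end{itemize}
We say $X$ {\bf passes through} a tangle if there is a sequence of moves, beginning with $X$, that matches the crossings, cusps and degrees of the tangle.

Two adjacent groups of strands are {\bf exchanged} if each strand of one group crosses each strand of the other exactly once, and nothing else happens.

\begin{observation} \label{obs:Invariance}
An exchange does not change the subquotient of any set of consecutive cells lying in one of the two groups. [The pushout squares fill a rectangular grid.] Moves that take place inside a group of consecutive cells do not change the subquotient of the whole group.
\end{observation}

The {\bf double} of a filtered object $C$ with $j$ cells is the acyclic filtered object
\[
DC = (0 \rightarrow C_1 \rightarrow \cdots \rightarrow C_j \rightarrow C_j/C_1 \rightarrow \cdots \rightarrow C_j/C_j).
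\]
The {\bf fan} is the following tangle that starts with $2j$ strands. For $i = 1, \ldots, j$ in turn, the $i$-th strand of the upper half descends until it lies just above the $i$-th strand of the lower half. Then the resulting $j$ pairs end at cusps.

\begin{lemma} \label{lem:Moves}
Let $X$ and $Y$ be acyclic filtered objects.
\begin{enumerate}
\item Every double $DC$ passes through the fan.
\item An exchange takes $X*Y$ to $Y*X$.
\item Let $C$ consist of the first $j$ cells of $X$. In $X * (DC)[1]$, the remaining cells of $X$ can be exchanged with the lower half of $(DC)[1]$. The result is $DC * X'$, where $X'$ is acyclic and begins with $X_{j+1}/X_j \rightarrow \cdots \rightarrow X_m/X_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A monotone path in a grid of pushout squares is a filtered object, and moving the path across one square is a crossing. For (1), use the grid $C_i/C_l$ with $0 \leq l \leq i \leq j$. The path $DC$ can be moved to the staircase $0, C_1, 0, C_2/C_1, 0, \ldots$, to which deaths apply. For (2), use the grid $X_i \oplus Y_l$. For (3), use the grid $X_i/X_l$ with $0 \leq l \leq j \leq i \leq m$, and note that $X_m/X_l \simeq C_l[1]$.
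\end{proof}

A linear at infinity Morse function $h$ with distinct critical values has a {\bf filtered spectrum} $X_i = \Sigma^\infty(\{h \leq c_i\}/\{h \leq c_0\})$, where $c_0 < \cdots < c_m$ separate the critical values. Stabilization changes it only by an overall shift, which we suppress.

\subsection{Sheaves and augmentations}

Let $R$ be a commutative ring. An {\bf $R$-sheaf} on $L \subset J^1B$ is a complex $F$ of sheaves of $R$-modules on $B \times \R$ that vanishes for $z \ll 0$, has singular support on $L$, and has microstalks that are free of rank one. We choose the sign convention that gives maps of stalks $F(x,z) \rightarrow F(x,z')$ for $z<z'$. The relative chains on the sublevel sets of a tame at infinity generating family form an $R$-sheaf; see \cite{Shende}. We use the following standard properties \cite{STZ, RuSu4}.

\begin{itemize}
\item[(S1)] Over a point where the sheets of $L$ are smooth and distinct, the stalks of $F$ form a filtered object with one cell for each sheet. The degrees of the cells form a Maslov potential.
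\item[(S2)] If the graphs of continuous functions $z_- < z_+$ are disjoint from the front, then $F(x,z_+(x))/F(x,z_-(x))$ is locally constant in $x$.
\item[(S3)] If the front over a path is a tangle, then the filtered object of $F$ passes through it. Conversely, a sequence of moves matching a tangle defines an $R$-sheaf on the tangle.
\end{itemize}

We also need the following known consequence of the surgery formula.

\begin{theorem}[\cite{GPS, EL, AE}] \label{thm:SheafAug}
Let $\Lambda \subset J^1\R^n$, $n \geq 2$, be a Legendrian sphere, and let $R$ be a field. If $\Lambda$ has an $R$-sheaf, then its DGA has a $\Z$-graded augmentation to $R$.
\end{theorem}

In more detail, the sheaf has compact support. By \cite[Theorem 1.1 and Section 6]{GPS}, it defines a module over the partially wrapped Floer cochains of a linking disk of $\Lambda$ in the standard ball, and the underlying complex of this module is the microstalk. That algebra is quasi-isomorphic to the DGA of $\Lambda$ with coefficients in chains on the based loop space \cite{EL, AE}. A module of rank one gives an augmentation. Since $\Lambda$ is simply connected, this augmentation factors through the ordinary DGA for degree reasons.

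\section{Arithmetic up to sign} \label{sec:Arithmetic}

\begin{definition}
A {\bf system} $\cE$ consists of a finite set of variables, two of which are named $\one$ and $\bc$, and a finite set of relations of the forms
\[
\mathrm{Sum}(t_1,t_2,t_3): \ \pm t_1 \pm t_2 \pm t_3 = 0, \qquad \mathrm{Prod}(t_1,t_2,t_3): \ t_1t_2 = \pm t_3.
\]
A relation is satisfied if it holds for some choice of signs.
\begin{itemize}
\item An {\bf $R$-solution} is a solution in the ring $R$ with $\one = 1$ and $\bc = 4$.
\item A {\bf weak solution} is a solution in non-negative integers with $\one = 1$ and with $\bc$ even and non-zero.
\end{itemize}
\end{definition}

\begin{proposition} \label{prop:Arithmetic}
From a polynomial $P$ one can compute a system $\cE$ such that:
\begin{enumerate}
\item If $P$ has a zero over $R$, then $\cE$ has an $R$-solution.
\item If $\cE$ has a weak solution, then $P$ has an integer zero.
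\item Every variable appears together with $\one$ in some $\mathrm{Sum}$ relation.
\end{enumerate}
\end{proposition}

\begin{proof}
After adding unknowns, $P=0$ becomes a list of equations of the forms $u+v = w$, $uv = w$ and $u = 1$. Replace each equation $u=1$ by $u = \pm 1$ and $uu = u$. Then replace each equation $uv = w$ by $w' = u+v+8uv$ and $w' = u+v+8w$, writing the latter as a chain of additions. We obtain a list of equations of the forms
\begin{equation} \label{eq:ThreeForms}
u = \pm 1, \qquad w = u+v+8uv, \qquad w = u+v.
\end{equation}
A zero of $P$ over $R$ extends to a solution of this list, and an integer solution of the list gives an integer zero of $P$.

\medskip

\noindent {\bf Step 1: Constants.} Introduce variables $d, y$ with relations $\mathrm{Sum}(\one,\one,d)$ and $\mathrm{Prod}(d,y,\bc)$. These are satisfied by $d=y=2$ when $\bc = 4$. In a weak solution, $d \in \{0,2\}$ and $dy \neq 0$, so $d=2$. Two more products produce a variable equal to $8$. We denote these two variables by $\mathbf{2}$ and $\mathbf{8}$.

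For a variable $t$, the condition $t \equiv \pm 1 \pmod 8$ is now expressed by $\mathrm{Prod}(\mathbf{8},t',t'')$ and $\mathrm{Sum}(t,t'',\one)$, with new variables $t', t''$. The condition $t \equiv \pm 2 \pmod 8$ is expressed in the same way.

\medskip

\noindent {\bf Step 2: Unknowns.} For each unknown $u$ in (\ref{eq:ThreeForms}), introduce a variable $t_u$ subject to $t_u \equiv \pm 1 \pmod 8$. In a weak solution, $t_u = |1+8u|$ for a unique integer $u$. We encode the three forms of equation as follows.
\begin{itemize}
\item For $u = \pm 1$, impose $\mathrm{Sum}(t_u, \mathbf{8}, \one)$. In a weak solution $t_u \in \{7,9\}$, so $u = \pm 1$.
\item For $w = u+v+8uv$, impose $\mathrm{Prod}(t_u,t_v,t_w)$. In a weak solution $(1+8u)(1+8v) = \pm(1+8w)$, and reduction modulo $8$ shows that the sign is $+$.
\item For $w = u+v$, introduce a variable $s \equiv \pm 2 \pmod 8$, and impose $\mathrm{Sum}(t_u,t_v,s)$ and $\mathrm{Sum}(t_w,\one,s)$. In a weak solution, the congruence on $s$ forces $s = |2+8u+8v| = |2+8w|$. Reducing modulo $8$ once more gives $w = u+v$.
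\end{itemize}
This proves (2). For (1), put $t_u = 1+8u$ and $s = 2+8w$, and give the auxiliary variables the evident values.

\medskip

\noindent {\bf Step 3.} For each variable $t$ introduced so far, add a new variable $t^+$ and the relation $\mathrm{Sum}(t,\one,t^+)$. This gives (3) and preserves (1) and (2).
\end{proof}

\section{Construction of $L$, Part 1: Tangles} \label{sec:Tangles}

\subsection{Unit tests} \label{ssec:Unit}

Let $p<q$ be consecutive strands with degrees $d, d+1$. A {\bf unit test} for this pair is either of the following tangles.
\begin{itemize}
\item In the {\bf cusp test}, $p$ and $q$ end at a cusp.
\item In the {\bf zigzag test}, strands $p'<q'$ with degrees $d-1, d$ are born just below $p$. Next, $q'$ crosses $p$. Finally, $q'$ and $q$ end at a cusp, leaving the pair $p'<p$.
\end{itemize}
The cusp test joins the strands $p$ and $q$, while the zigzag test does not. This choice will let us control the topology of $L$.

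\begin{lemma} \label{lem:Unit}
If a filtered object over $\Z$ passes through a unit test, then the tested pair has value $1$. Conversely, over any $R$, a filtered object whose tested pair has a unit as its value passes through both tests.
\end{lemma}

\begin{proof}
For the cusp test both claims are clear. In the zigzag test, the initial and final pairs have the same subquotient, by Observation \ref{obs:Invariance}. The initial pair has no homology in degree $d-1$. Hence the final pair has value $1$, and the subquotient is zero.

For the converse, a pair whose value is a unit has the form $Y \rightarrow Y \oplus R[d] \rightarrow Y$. After the birth we have
\[
Y \rightarrow Y \oplus R[d-1] \rightarrow Y \rightarrow Y \oplus R[d] \rightarrow Y.
\]
For the crossing, use the direct sum of $Y$ with the pushout square that exhibits $R[d]$ as the suspension of $R[d-1]$. The new sequence has the same form, so its top two cells can die.
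\end{proof}

\subsection{Comparison tangles}

Suppose that the strands over a point are divided into consecutive groups, called {\bf blocks}. Suppose that one block contains a {\bf marked pair} with degrees $0,1$, with $j$ strands of that block below it. Suppose that a second block has four strands with degrees $1,2,2,3$. The {\bf comparison tangle} consists of the following steps.
\begin{enumerate}
\item Exchange blocks until the second block lies directly above the first.
\item Create $2j$ strands between these two blocks by a reversed fan. Exchange their lower half with all but the lowest $j$ strands of the first block. Remove the lowest $2j$ strands of the enlarged block by a fan. The marked pair is now at the bottom of the first block.
\item Exchange the lower pair of the second block with all strands of the first block other than the marked pair.
\item The marked pair and the lower pair of the second block now form four consecutive strands. Cross the middle two, and apply a unit test to each of the two resulting pairs.
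\end{enumerate}

\begin{lemma} \label{lem:Compare}
\begin{enumerate}
\item If a filtered object over $\Z$ passes through the comparison tangle, then the marked pair and the lower pair of the second block have the same value.
\item Over any $R$, suppose that all blocks are acyclic and that the second block is $(DC)[1]$, where $C$ is a pair with the same value as the marked pair. Then the filtered object passes through the comparison tangle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Observation \ref{obs:Invariance}, neither value changes during the first three steps. By Lemma \ref{lem:Unit}, the four strands in the last step have zero subquotient. Thus the subquotients of the two pairs agree up to a shift.

(2) The first step is Lemma \ref{lem:Moves} (2), and the second is Lemma \ref{lem:Moves} (1) and (3). After these steps, the first block is acyclic and its first two cells are isomorphic to $C$. The third step is Lemma \ref{lem:Moves} (3) again, and it produces $DC$. The crossing of the fan turns $DC$ into two pairs whose values are units, so Lemma \ref{lem:Unit} applies.
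\end{proof}

\section{Construction of $L$, Part 2: The standard fronts} \label{sec:Fronts}

We define three fronts over the unit disk $\Delta \subset \C$ and one over an annulus. We use $x_0 = 1 \in \partial \Delta$ as a base point.

\begin{convention}
In this section, the degrees of a sheaf are assumed to agree with the stated degrees of the sheets.
\end{convention}

\subsection{The variable front}

This front has four horizontal sheets with degrees $1,2,2,3$. By (S2), the value of its lower pair is constant on $\Delta$ for any $\Z$-sheaf.

\subsection{The product front}

Write $\sigma_i$ for a crossing of the strands $i$ and $i+1$. Consider the tangle $\sigma_2 \sigma_1 \sigma_1 \sigma_3 \sigma_2$ on eight strands with degrees $0,1,0,1,1,2,1,2$. The degrees appear in this order at both ends. The product front is the pullback of this tangle by a linear projection of $\Delta$ that sends $x_0$ to the initial end. We mark the two lowest pairs at each end, and denote their values by $t_1,t_2$ at the initial end and by $t_0, t_3$ at the final end.

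\begin{lemma} \label{lem:Product}
For every $\Z$-sheaf on the product front, $t_1t_2 = t_0t_3$. Conversely, for any $t_1,t_2 \in \pi_0R$, there is a double $DC$ that passes through the tangle with values $t_1$, $t_2$, $t_0 = 1$ and $t_3 = t_1t_2$.
\end{lemma}

\begin{proof}
The subquotient of the lowest four sheets is constant. At either end it is the cone of a triangular map $\Z^2 \rightarrow \Z^2$, and its homology determines the absolute value of the determinant. This proves the first claim.

For the converse, let $C$ have cells $p_1,q_1,p_2,q_2$ with degrees $0,1,0,1$ and
\[
\partial q_1 = t_1p_1, \qquad \partial q_2 = p_1 + t_2p_2.
\]
After $\sigma_2$, the order is $p_1,p_2,q_1,q_2$. Use the two crossings $\sigma_1$ to change the lowest cell first to $p_2$ and then to $p = p_1 + t_2p_2$. After $\sigma_3$, the order is $p,p_2,q_2,q_1$. Since $\partial q_2 = p$, the last crossing is possible. It gives the order $p,q_2,p_2,q_1$, with $\partial q_1 = t_1p - t_1t_2p_2$.
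\end{proof}

\subsection{The sum front}

The family
\begin{equation} \label{eq:Cubic}
\mathrm{Re}(\zeta^3/3 - x \zeta), \qquad x \in \Delta, \ \zeta \in \C,
\end{equation}
generates a Legendrian disk. Its two sheets are the graphs of $\pm \frac{2}{3}\mathrm{Re}(x^{3/2})$. They cross along three rays that divide $\Delta$ into three sectors. We give these sheets degree $0$. The sum front consists of this disk together with four horizontal sheets above it, with degrees $1,1,1,2$. In each sector we mark the pair formed by the second and third sheets. Denote the three values by $t_1,t_2,t_3$.

\begin{lemma} \label{lem:Sum}
For every $\Z$-sheaf on the sum front, $\pm t_1 \pm t_2 \pm t_3 = 0$ for some choice of signs.
\end{lemma}

\begin{proof}
The subquotient of the lowest two sheets is a constant group $E \cong \Z^2$, and the third sheet is attached along a constant vector $\nu \in E$. In the $i$-th sector, the lowest sheet is a summand $\Z v_i \subset E$. Any two sectors meet along a crossing arc, so any two of the $v_i$ form a basis. After changing signs, we may thus assume that $v_1+v_2+v_3=0$. The claim follows, since $t_i = |\det(v_i,\nu)|$.
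\end{proof}

\subsection{The annulus} \label{ssec:Annulus}

Let $\beta$ be the front over $\R/\Z$ obtained by closing up the three strand tangle $\sigma_1\sigma_2$. We take it to be horizontal near $0$. Let $A = \R/\Z \times [-1,1]$, with coordinates $(\theta,r)$. Fix a smooth function $\rho(r)$ that equals $0$ for $r \leq 0$ and equals $14$ near $r=1$. We define a front over $A$ with two layers.
\begin{itemize}
\item The {\bf lower layer} is the pullback of $\beta$ by $\theta$. Its sheets $p_1<p_2<p_3$ have degree $0$.
\item The {\bf upper layer} is the pullback of $\beta$ by $\theta + \rho(r)$, translated to lie above the lower layer. Its sheets $q_1<q_2<q_3$ have degree $1$.
\end{itemize}
The front is horizontal near the segment $\{0\} \times [-1,0]$. Choose a small disk centered at $(0,-1/2)$ inside this horizontal region, and call it the {\bf island}. Over the island, we replace the front by the rotation of the following tangle, read from the boundary toward the center: $q_1$ crosses $p_3$, then crosses $p_2$, and then the pair $p_1 < q_1$ undergoes the zigzag test. The resulting Legendrian still consists of two annuli.

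Finally, attach a strip to $A$ along a short boundary arc centered at $(0,1)$. Along this strip, $q_1$ crosses $p_3$. At its far end we mark the pair $p_2 < q_1$.

\begin{lemma} \label{lem:Annulus}
For every $\Z$-sheaf on this front, the value of the marked pair is even and non-zero.
\end{lemma}

\begin{proof}
We work on the universal cover $\R \times [0,1]$ of the part of $A$ where $r \geq 0$. There the subquotients of the two layers are constant, say $E$ and $E'[1]$, with $E \cong E' \cong \Z^3$. The attaching map is a constant homomorphism $\delta : E' \rightarrow E$. Translation of $\theta$ by $1$ induces automorphisms $M$ of $E$ and $M'$ of $E'$ with $\delta M' = M \delta$.

\medskip

\noindent {\bf Step 1.} Let $\Z v \subset E$ be the summand given by the lowest sheet along $\theta = 0$. Along $\theta = i$, the lowest sheet gives $\Z M^iv$. The crossing $\sigma_1$ between $\theta = i$ and $\theta = i+1$ shows that the lowest two sheets along $\theta = i$ give $\Z M^iv \oplus \Z M^{i+1}v$. The crossing $\sigma_2$ between $\theta = 0$ and $\theta = 1$ then shows that $v, Mv, M^2v$ is a basis of $E$. Thus we can identify
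\[
E = \Z[T]/(\chi), \qquad v = 1, \qquad M = T,
\]
where $\chi$ is a monic cubic polynomial with constant term $\pm 1$.

\medskip

\noindent {\bf Step 2.} Let $\Z v' \subset E'$ be given by $q_1$ at $(0,0)$. Follow a path from $(0,0)$ to the center of the island. The two crossings show that $\delta v' \in \Z v$, and the unit test shows that $\delta v' = \pm v$.

The flag defined by the upper layer is constant along the curve $\theta + \rho(r) = 14$, which joins $(14,0)$ to $(0,1)$. Hence, at $(0,1)$, the cell $q_1$ is attached along $\delta (M')^{14}v' = \pm M^{14}v$. At the same point, $p_1$ and $p_2$ correspond to $v$ and $Mv$. Since $q_1$ crosses $p_3$ along the strip, we obtain
\begin{equation} \label{eq:Fourteen}
T^{14} \equiv c\,T + c' \pmod{\chi}
\end{equation}
for some integers $c,c'$. The value of the marked pair is $|c|$.

\medskip

\noindent {\bf Step 3.} Suppose that $\chi$ is reducible modulo $2$. Then it reduces to $T^3+1$ or $(T+1)^3$. In both cases $T^{12} \equiv 1$ modulo $(2,\chi)$, so $T^{14} \equiv T^2$, which contradicts (\ref{eq:Fourteen}). Therefore $E/2E$ is the field with eight elements. There $T^7 = 1$, so $c$ is even.

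Suppose that $c = 0$. Then $c' = \pm 1$, since $M$ is invertible, so the roots of $\chi$ are roots of unity. But $\chi$ is irreducible over $\Q$, and no cyclotomic polynomial has degree $3$. Hence $c \neq 0$.
\end{proof}

The congruence (\ref{eq:Fourteen}) does have a solution:
\begin{equation} \label{eq:Solution}
T^{14} \equiv 4T-3 \pmod{T^3+T^2-1}.
\end{equation}
[Modulo this cubic, $T^4 \equiv T^2+T-1$ and $T^5 \equiv 1-T$. Thus $T^{14} \equiv (1-T)^2(T^2+T-1) \equiv 4T-3$.]

\section{Construction of $L$, Part 3: Assembly} \label{sec:Assembly}

Let $\cE$ be the system provided by Proposition \ref{prop:Arithmetic}. We build a planar surface $S$, diffeomorphic to an annulus, and an embedded Legendrian $L \subset J^1S$.

\medskip

\noindent {\bf Step 1.} Over $\Delta$, place the following fronts one above another. Each of them is a block.
\begin{itemize}
\item At the bottom, place six horizontal sheets that match the far end of the strip from Section \ref{ssec:Annulus}. Label their marked pair with $\bc$.
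\item For each variable, place a variable front.
\item For each relation $\mathrm{Sum}(t_1,t_2,t_3)$, place a sum front. Label its marked pairs with $t_1,t_2,t_3$.
\item For each relation $\mathrm{Prod}(t_1,t_2,t_3)$, place a product front. Label its marked pairs with $t_1,t_2,t_3$, and with $\one$ in the place of $t_0$.
\end{itemize}

\noindent {\bf Step 2.} Extend the strip, and attach its end to $\Delta$ at $x_0$. We call the extended strip the {\bf bridge}. Moving along the bridge from $\Delta$ toward $A$, remove each block other than the bottom one by a fan.

\medskip

\noindent {\bf Step 3.} For each marked pair, attach a strip, called a {\bf leaf}, along a short arc of $\partial \Delta$ over which that pair is defined. We choose these arcs to be disjoint from one another and from the bridge. Along the leaf, use the comparison tangle between the marked pair and the variable front of its label. Attach one further leaf, and along it apply a unit test to the lower pair of the variable front of $\one$.

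\medskip

Let $S$ be the union of $A$, the bridge, $\Delta$ and the leaves. It remains to choose the types of the unit tests on the leaves.

\begin{proposition} \label{prop:Topology}
The unit tests can be chosen so that $L$ is connected, and so that $L$ becomes a disk after its two boundary circles over $r = -1$ are capped off.
\end{proposition}

\begin{proof}
First use zigzag tests everywhere. Then $L$ is a disjoint union of disks and two annuli, which we call pieces. [Each fan on the bridge attaches every sheet in the upper half of a block to the lower half along a single arc. In a comparison tangle, each newly created disk is attached to the rest of $L$ along a single arc.] Changing a zigzag test to a cusp test has the effect of joining two pieces by a band. Form the graph whose vertices are the pieces and whose edges are the unit tests on the leaves. It suffices to show that this graph is connected, since we can then use cusp tests along a spanning tree.

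Each variable front and each sum front contributes two pieces. A comparison joins the two pieces of a variable to the pieces that contain the two sheets of the marked pair. The two pieces of $\one$ are joined to one another by the last leaf. By Proposition \ref{prop:Arithmetic} (3), the pieces of every variable are connected to those of $\one$ through a sum front. Every remaining piece contains a sheet of some marked pair, and so is joined to a variable.
\end{proof}

We fix such a choice from now on.

\begin{proposition} \label{prop:Sound}
If $L$ has a $\Z$-sheaf, then $\cE$ has a weak solution.
\end{proposition}

\begin{proof}
Since $L$ is connected, its Maslov potential is unique up to a constant. After a shift, the sheaf therefore has the stated degrees. Assign to each variable the value of the lower pair of its front. By Lemma \ref{lem:Compare}, each marked pair has the value of its label. Lemmas \ref{lem:Product} and \ref{lem:Sum} show that the relations hold, given that $\one = 1$ by Lemma \ref{lem:Unit}. Finally, $\bc$ is even and non-zero by Lemma \ref{lem:Annulus}.
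\end{proof}

\section{Proof of Theorem \ref{thm:Main}, Part 1: Generating families for $L$} \label{sec:GF}

This section proves the following converse to Proposition \ref{prop:Sound}.

\begin{proposition} \label{prop:Complete}
\begin{enumerate}
\item If $\cE$ has a $\Z$-solution, then $L$ has a linear at infinity generating family.
\item If $\cE$ has an $R$-solution, then $L$ has an $R$-sheaf whose restriction over $A$ comes from a linear at infinity generating family.
\end{enumerate}
In both cases, the negative eigenbundle of the fiber Hessian is orientable along the two boundary circles of $L$ over $r=-1$.
\end{proposition}

The proof is given at the end of the section, after three preliminary constructions.

\subsection{Realizing tangles}

\begin{lemma} \label{lem:Realize}
Let $h$ be a linear at infinity Morse function with distinct critical values whose filtered spectrum passes through a tangle. If $h$ is sufficiently stabilized, then it is the initial function of a linear at infinity generating family for the tangle that induces the given sequence of filtered spectra. If all moves take place above a regular value $c$, then the family can be taken to be constant near $\{h \leq c\}$.
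\end{lemma}

\begin{proof}
First add many negative squares, and then many more positive squares. The numbers required depend only on the original $h$ and the degrees in the tangle, so we stabilize once at the outset.

Births can be inserted at any regular level. After stabilization, the regular level sets are simply connected and all indices and coindices are large. Hence deaths are realized by the cancellation theorem \cite[Theorem 6.4]{Milnor}.

Now consider a crossing of critical points $p, q$, and let $\lambda$ be the index of $q$. Choose regular values $c_- < h(p) < c_0 < h(q)$, with $p$ the only critical point between $c_-$ and $c_0$. Put $Y_- = \{h \leq c_-\}$, $Y_0 = \{h \leq c_0\}$ and $V = h^{-1}(c_0)$. Let $S_q, S_p \subset V$ be the descending sphere of $q$ and the ascending sphere of $p$. The crossing is specified by a stable lift of $S_q \rightarrow Y_0$ to $Y_-$.

The negative squares make $Y_-$ and $Y_0$ highly iterated suspensions, up to homotopy. By the Freudenthal theorem, the stable lift is represented by a homotopy of $S_q$ in $Y_0$ that ends in $Y_-$. The positive squares make the maps
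\[
V \rightarrow Y_0 \qquad \mbox{and} \qquad V \setminus S_p \rightarrow Y_-
\]
more than $(\lambda+1)$-connected, where the second map is given by the gradient flow. [A sublevel set is built from its boundary by attaching cells whose dimensions are the coindices of the critical points. Moreover, the flow identifies $V \setminus S_p$ with the complement in $h^{-1}(c_-)$ of a sphere of large codimension.] Thus the homotopy may be taken in $V$, ending in $V \setminus S_p$. Since $\dim V > 2\lambda$, general position makes it an isotopy.

Realize this isotopy by a change of gradient-like vector field \cite[Lemma 4.7]{Milnor}. The descending disk of $q$ now reaches the level $c_-$. Lowering $h$ in a neighborhood of this disk moves $q$ below $p$; compare \cite[Theorem 4.1]{Milnor}. The new intermediate sublevel set is homotopy equivalent to the union of $Y_-$ with the disk, so it realizes the given lift.

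Each of these modifications has compact support near the levels involved, which gives the final claim.
\end{proof}

\subsection{Doubling}

Let $f: U \rightarrow \R$ generate $K \subset J^1B$. Let $a : B \rightarrow [-1,\infty)$ be a smooth function whose pullback to $K$ has $0$ as a regular value. We write $K(a)$ for the Legendrian generated by $f + w^3 - aw$, where $w \in \R$ is a new fiber variable. Its front lies over $\{a \geq 0\}$. It consists of the two translates of the front of $K$ by $\pm \mu(a)$, where $\mu(a) = 2(a/3)^{3/2}$, joined by cusp edges over $\{a = 0\}$. In all of our applications, $K(a)$ is embedded. Below, $\nabla$ denotes the fiberwise gradient.

\begin{lemma} \label{lem:Double}
Suppose that $\alpha : U \rightarrow [0,1]$ equals $1$ near the fiber critical set of $f$, and put $b = \alpha(a+1)-1$. Assume that $b+1$ has compact support and that
\begin{equation} \label{eq:Slow}
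|\nabla f| > \sqrt{b/3}\, |\nabla b| \qquad \mbox{wherever $b \geq 0$ and $\nabla b \neq 0$.}
\end{equation}
Then $K(a)$ has a linear at infinity generating family.
\end{lemma}

\begin{proof}
The fiber critical points of $f + w^3 - bw$ satisfy $3w^2 = b$ and $\nabla f = w \nabla b$. By (\ref{eq:Slow}), they satisfy $\nabla f = 0$. Hence this family also generates $K(a)$.

Embed a neighborhood of the support of $b+1$ fiberwise in $B \times \R^k$, and take a fiberwise tubular neighborhood with normal coordinate $y$. On it, replace $f$ and $b+1$ by
\[
\tilde{f} = f + N|y|^2 \qquad \mbox{and} \qquad \tilde{b}+1 = \gamma(N|y|^2)\,(b+1).
\]
Here $\gamma$ is a compactly supported cutoff function that equals $1$ near $0$ and has very small derivative. The constant $N$ is so large that $\tilde{b}+1$ is supported inside the tubular neighborhood. The $y$-derivative of $\tilde{f} + w^3 - \tilde{b}w$ is $2Ny\,(1 - w(b+1)\gamma')$. Since $w$ is bounded on the fiber critical set, all fiber critical points have $y=0$.

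Now extend $\tilde{b}$ by $-1$, and extend $\tilde{f}$ from a neighborhood of the support of $\tilde{b}+1$ to a compactly supported function on $B \times \R^k$. There are no fiber critical points where $\tilde{b} = -1$, so $g = \tilde{f} + w^3 - \tilde{b}w$ generates $K(a)$. Outside of a compact set, $\partial_w g > 0$. We can therefore choose a function $\kappa$ that agrees with $g$ outside of a larger compact set and has $\partial_w \kappa > 0$ everywhere. With $\kappa$ as a fiber coordinate in place of $w$, the family $g$ is linear at infinity.
\end{proof}

There are two situations in which (\ref{eq:Slow}) is easy to arrange.
\begin{itemize}
\item[(D1)] Suppose that $U$ is a bundle over a compact base, with a complete fiber metric for which $|\nabla f| \geq 1$ outside of a compact set. Then, for any $a$, we can take $\alpha$ equal to $1$ on that set, with very small gradient.
\item[(D2)] Suppose that $\alpha$ has compact support. Then (\ref{eq:Slow}) holds wherever $a$ is a small enough positive constant.
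\end{itemize}
In the situation (D1), the sublevel set of the new family at height $z$, taken relative to a very low sublevel set, is naturally equivalent to
\begin{equation} \label{eq:Cone}
\{f \leq z + \mu(a)\}/\{f \leq z - \mu(a)\}.
\end{equation}
[In the $w$-direction, a sublevel set is a half line, together with an extra interval exactly when $b>0$ and $z - \mu(b) < f \leq z+\mu(b)$. Deforming $\alpha$ to $1$ introduces no critical points, and $N|y|^2$ is positive definite.] In particular, when $a$ is a large constant, the filtered spectra of the new family are the doubles of those of $f$.

\subsection{Splicing}

\begin{construction} \label{con:Splice}
Let $g_y$ be a linear at infinity family over a compact manifold $Y$, and let $c$ be a regular value of every $g_y$. Let $y_0, y_1 : B \rightarrow Y$ be homotopic maps. Transporting the level sets near $c$ along the homotopy gives compactly supported diffeomorphisms $\psi_x$ of $\R^k$. They carry $\{g_{y_0(x)} \leq c\}$ to $\{g_{y_1(x)} \leq c\}$ and satisfy $g_{y_1(x)} \circ \psi_x = g_{y_0(x)}$ near the level $c$. The {\bf spliced family} over $B$ equals $g_{y_0(x)}$ below this level and $g_{y_1(x)} \circ \psi_x$ above it. It is linear at infinity. Its front is pulled back by $y_0$ below $c$ and by $y_1$ above $c$.
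\end{construction}

\begin{proof}[Proof of Proposition \ref{prop:Complete}]
We treat each block separately, and then extend over the leaves.

\medskip

\noindent {\bf Step 1: The annulus.} Attach three orientable $1$-handles to $S^2 \times (-\infty,0]$ at increasing heights, and add a cylindrical upper end. This gives a proper Morse function. Let $v_0,v_1,v_2$ be the classes of the oriented cores in the homology relative to the lower end. Deform the function and the attaching maps as follows.
\begin{enumerate}
\item Raise the lowest handle above the other two. This produces the tangle $\sigma_1\sigma_2$.
\item Slide one of its feet over the handle $v_2$, so that its core represents $v_0 - v_2$.
\item Move the feet by an isotopy of $S^2$, so that the three oriented handles, in their new order, occupy the original three positions.
\end{enumerate}
The final manifold and function coincide with the initial ones. We obtain a generating family for $\beta$ on a bundle over $\R/\Z$. Its monodromy sends $(v_0,v_1,v_2)$ to $(v_1,v_2,v_0-v_2)$, so its characteristic polynomial is $T^3+T^2-1$. The orientations of the cores orient the negative eigenbundle.

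Apply Lemma \ref{lem:Double} in the situation (D1), with $a$ a large constant. The result is a linear at infinity family over $\R/\Z$ with two layers, separated by a regular value. Splice it using $y_0 = \theta$ and $y_1 = \theta + \rho(r)$ and the linear homotopy between them. This gives a family over $A$, which we may take to be constant near the island. The negative eigenbundles of both layers are orientable.

At $(0,0)$, the filtered spectrum is a double, so $q_1$ is attached along $v_0$. It therefore passes through the tangle of the island. As in Step 2 of the proof of Lemma \ref{lem:Annulus}, at $(0,1)$ the cell $q_1$ is attached along $\pm T^{14}v_0$. By (\ref{eq:Solution}), this is $\pm(4v_1 - 3v_0)$. Hence $q_1$ can cross $p_3$, and the marked pair has value $4$. Lemma \ref{lem:Realize} now realizes the island and the crossing. We extend the family constantly over the rest of the bridge and over $\Delta$. For (2), take the $R$-sheaf of this family.

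\medskip

\noindent {\bf Step 2: Variables and products.} For a variable, use $(DC)[1]$, where $C$ is a pair whose value is given by the solution. For a product relation, use the double provided by Lemma \ref{lem:Product}. In each case, the double is created from the empty filtered object by the reversed fan on the bridge, and then passes through the tangle that defines the front over $\Delta$. Now (S3) gives an $R$-sheaf. For a $\Z$-solution we work over $\bS$ instead, and Lemma \ref{lem:Realize}, starting from a linear function, gives a generating family.

\medskip

\noindent {\bf Step 3: Sums.} Apply Lemma \ref{lem:Double} to the family (\ref{eq:Cubic}), with $a$ a large constant, and stabilize. This gives a linear at infinity family $g_x$ over $\Delta$ whose two layers are separated by a regular value $c$. At $x_0$, its filtered spectrum $X$ has four cells, and $E = X_2$ is free of rank two. Let $v_1,v_2,v_3$ be as in the proof of Lemma \ref{lem:Sum}. Choose signs so that the values in the given solution satisfy $t_1+t_2+t_3=0$. There is then a vector $\nu$ in $E$, with coefficients in $R$, such that $\det(v_i,\nu) = t_i$ for all $i$. Put $C = (0 \rightarrow X_1 \rightarrow E \rightarrow E/\nu)$.

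For (2), use the $R$-sheaf of $g$ below the level $c$. Above that level, use the remaining terms of $DC$, constant over $\Delta$.

For (1), perform a birth of cells with degrees $1,2$ on top of $X$. Lower the new cell of degree $1$ past the top two cells of $X$, using the pushout squares formed by the maps $X_i \rightarrow X_i/\nu$ for $i = 2,3,4$. The result is $DC$. By Lemma \ref{lem:Realize}, it is the filtered spectrum of a function $h$ that agrees with $g_{x_0}$ near $\{g_{x_0} \leq c\}$. Apply Construction \ref{con:Splice} with $y_0(x) = x$ and $y_1(x) = x_0$, using $h$ in place of $g_{x_0}$ above the level $c$.

In both cases, the marked pairs have values $t_1,t_2,t_3$, and the filtered object at $x_0$ is a double. We extend along the fan on the bridge by Lemma \ref{lem:Moves} (1), together with (S3) or Lemma \ref{lem:Realize}.

\medskip

\noindent {\bf Step 4: Stacking and the leaves.} The families from Steps 2 and 3 have no critical points beyond their fans. Extend them constantly over the rest of the bridge and over $A$. After stabilizing, all of our families have the form $\ell + \varphi_i$, with the same linear form $\ell$, the same shift in degree, and compactly supported $\varphi_i$. Translate the $\varphi_i$ far apart in a direction in which $\ell$ increases, and form $\ell + \sum \varphi_i$. This generates $L$ over the complement of the leaves. For sheaves, we take the direct sum instead.

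At the start of each leaf, all blocks are acyclic and each marked pair has the value of its label. By Lemmas \ref{lem:Unit} and \ref{lem:Compare} (2), the filtered object passes through the tangle on the leaf. Finally, (S3) or Lemma \ref{lem:Realize} extends the sheaf or the family over the leaves.
\end{proof}

\section{Proof of Theorem \ref{thm:Main}, Part 2: The sphere $\Lambda_P$} \label{sec:Sphere}

\subsection{Capping off $L$}

The crossing arcs and cusp edges of $L$ are transverse to $\partial S$, and $L$ restricts to an embedded Legendrian link over $\partial S$. After a reparametrization near $\partial S$, we can add collars to both boundary circles over which $L$ is constant in the radial direction. Sheaves and generating families extend over the collars by pullback. We call the disk enclosed by the inner collar the {\bf hole}.

Over the boundary of the hole, each layer is a connected $3$-fold cover without cusps. The same is true of the boundary of the Legendrian disk generated by
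\begin{equation} \label{eq:Quartic}
\mathrm{Re}(\zeta^4/4 - x\zeta), \qquad x \in \Delta, \ \zeta \in \C.
\end{equation}
Place two copies of this disk, at different heights, over the middle of the hole. Join them to the two layers by interpolating the height functions on the $3$-fold covers. For a generic interpolation, the result is an embedded Legendrian $\widehat{L}$. By Proposition \ref{prop:Topology}, $\widehat{L}$ is a disk.

\begin{lemma} \label{lem:Cap}
Let $f$ be one of the generating families from Proposition \ref{prop:Complete}. Then the restriction of $f$ to a neighborhood of its fiber critical set extends over the hole to a function that generates $\widehat{L}$ there.
\end{lemma}

\begin{proof}
Over the inner collar, the fiber critical points of $f$ are non-degenerate. The negative eigenbundle is orientable, and so is the positive one, since the fiber is $\R^k$. Both are therefore trivial. By the parametrized Morse lemma, near each of the two components of the fiber critical set, $f$ is the sum of the height function and a constant quadratic form.

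For (\ref{eq:Quartic}), the critical set is $\{x = \zeta^3\}$. At $\zeta \neq 0$, the positive and negative eigenlines are spanned by $1/\zeta$ and $i/\zeta$. Thus a suitable stabilization has the same normal form near its boundary. Glue the neighborhoods using these normal forms, and interpolate the height functions.
\end{proof}

\subsection{Definition of $\Lambda_P$}

Choose a smooth function $a : \R^2 \rightarrow [-1,\infty)$ as follows.
\begin{itemize}
\item On $S$, it is a constant so large that the two translates of the front of $L$ by $\pm \mu(a)$ are separated by a horizontal plane.
\item Across the outer collar, it is a strictly monotone function of the radial coordinate that reaches $-1$. Beyond that collar, $a = -1$.
\item Across the first half of the inner collar, it is a strictly monotone function of the radial coordinate that reaches a small constant $\epsilon>0$. On the second half and on the hole, $a = \epsilon$.
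\end{itemize}
We take the radial derivative of $a$ to be non-zero in the interiors of the two transition regions. Define
\[
\Lambda_P = \widehat{L}(a).
\]
As a manifold, $\Lambda_P$ is the double of a disk, so it is a sphere. It is embedded. [Over $S$, the two translates are separated. Where $a$ is positive and varying, their radial slopes are non-zero and have opposite signs. Where $a = \epsilon$, they are small vertical translates of a compact embedded Legendrian.] The Legendrian isotopy class of $\Lambda_P$ does not change when $\epsilon$ is decreased.

\begin{remark} \label{rem:Effective}
The construction is effective. The only generic choice is made over the hole, and it is independent of $P$, so we make it once and for all. The rest of $\Lambda_P$ is assembled from the standard fronts by stacking, by inserting tangles given as explicit words in crossings and cusps, and by the formula for $\widehat{L}(a)$. Using piecewise polynomial functions throughout, we can output $\Lambda_P$ as a semialgebraic set.
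\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
(a) $\Rightarrow$ (b): By Propositions \ref{prop:Arithmetic} and \ref{prop:Complete}, $L$ has a linear at infinity generating family $f$. Extend it over the hole, near its fiber critical set, by Lemma \ref{lem:Cap}. Over $S$, the outer collar and the first half of the inner collar, choose $\alpha$ as in (D1). Over the second half of the inner collar, shrink the support of $\alpha$ into a small neighborhood of the fiber critical set. Then extend $\alpha$ over the hole with compact support in the domain of $f$. By (D2), the inequality (\ref{eq:Slow}) holds everywhere once $\epsilon$ is small. Lemma \ref{lem:Double} now gives a linear at infinity generating family for $\Lambda_P$.

(b) $\Rightarrow$ (c) $\Rightarrow$ (d): The first implication holds by definition. For the second, take chains on sublevel sets.

(d) $\Rightarrow$ (a): Restrict the sheaf to the part of $S \times \R$ below the plane that separates the two translates. This is a $\Z$-sheaf on $L$. By Propositions \ref{prop:Sound} and \ref{prop:Arithmetic}, $P$ has an integer zero.

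It remains to prove (2). If $P$ has a zero over $R$, let $F$ be the $R$-sheaf on $L$ from Proposition \ref{prop:Complete}. Over the complement of the hole, form the sheaf with stalks
\[
F(x, z+\mu(a))/F(x, z - \mu(a)) \quad \mbox{where $a > 0$}, \qquad 0 \quad \mbox{where $a \leq 0$}.
\]
This is an $R$-sheaf on $L(a)$. It is the convolution, in the $z$-direction, of $F$ with the sheaf of the family $w^3 - aw$. Over $A$ and the inner collar, $F$ comes from a generating family. Apply Lemmas \ref{lem:Cap} and \ref{lem:Double} to that family, exactly as above. We obtain a linear at infinity generating family for the part of $\Lambda_P$ over $A$, the inner collar and the hole. By (\ref{eq:Cone}), its $R$-sheaf agrees over $A$ with the sheaf just defined. Gluing the two along $A$ gives an $R$-sheaf on $\Lambda_P$. When $R$ is a field, Theorem \ref{thm:SheafAug} provides the augmentation.
\end{proof}

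\begin{remark} \label{rem:Higher}
For $n > 2$, let $\eta : \R^{n-2} \rightarrow [0,1]$ be a radial bump function with $\eta(0)=1$. Assume that its only critical point in $\{\eta > 0\}$ is a non-degenerate maximum at $0$. Replace $\widehat{L}$ by $\widehat{L} \times \R^{n-2}$, and replace $a$ by $\eta\,(a+1)-1$. The resulting double is an embedded $n$-sphere in $J^1\R^n$ whose slice over $\R^2 \times \{0\}$ is $\Lambda_P$. The inequality (\ref{eq:Slow}) is preserved, so the constructions of generating families and sheaves go through unchanged. The implication (d) $\Rightarrow$ (a) follows by restricting to the slice. Thus Theorem \ref{thm:Main} and its corollaries hold for Legendrian $n$-spheres in $\R^{2n+1}$ for every $n \geq 2$.
\end{remark}

\end{document}
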